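\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Heat kernel along abnormal geodesics]{Sharp exponential estimates of the heat kernel along abnormal geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a power of $t$, the small time behavior of the heat kernel of a rank two sub-Laplacian along a regular abnormal geodesic of corank one. Before the first conjugate point, the Gaussian $\exp(-d^2/4t)$ has to be multiplied by $\exp(-c/\sqrt t)$ with an explicit $c>0$; beyond that point, this factor disappears.
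\end{abstract}

\maketitle

\section{Statement of the result}\label{sec:res}

Let $M$ be a connected manifold of dimension $n\ge3$ with a smooth positive density, and let $D\subset TM$ be a bracket generating distribution of rank two with a smooth inner product. We assume that the associated distance $\dist$ is complete. In a local orthonormal frame $X,Y$ of $D$, the sub-Laplacian is
$$
\Delta=X^2+Y^2+(\dv X)X+(\dv Y)Y .
$$
We denote by $p_t(x,y)$ the kernel of $e^{t\Delta}$.

Let $\gamma\colon[0,d]\to M$ be a smooth embedded horizontal curve of unit speed, and choose the frame so that $\gamma'=Y$. The curve is \emph{abnormal} if some nonzero covector field $\lambda(s)$ along $\gamma$ annihilates $D$ and is invariant under the flow of $Y$. The dimension of the space of such fields is the \emph{corank} of $\gamma$. Following Liu and Sussmann \cite{LS}, we call $\gamma$ \emph{regular} if $\lambda$ can be chosen so that
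$$
q(s)=\tfrac12\big\langle\lambda(s),[X,[X,Y]]\big\rangle
$$
has no zeros. We then normalize $\lambda$ by $q>0$ and $\max q=1$, and put
$$
\ell=\int_0^d\sqrt{q(s)}\,ds .
$$

For a suitable frame there are coordinates $(s,u,w,z)\in\R\times\R\times\R^{n-3}\times\R$ near $\gamma$ in which $\gamma(s)=(s,0,0,0)$, $\lambda=dz$ and
\begin{equation}\label{adapted}
X=\partial_u,\qquad Y=\partial_s+u\,\big(a\,\partial_s+b\,\partial_u+g\cdot\partial_w+f\,\partial_z\big);
\end{equation}
see Section \ref{sec:prep}. We write $a(s),b(s),g(s)$ for the values of the coefficients on $\gamma$. The linear part of $f$ in $(u,w)$ along $\gamma$ has the form $q(s)u+e(s)\cdot w$. The \emph{second variation} of $\gamma$ (cf.\ \cite{AS}) is the quadratic form
$$
Q(v)=\int_0^d\big(qv^2+v\,e\cdot w_v\big)\,ds,\qquad w_v(s)=\int_0^s gv,
$$
on the space $\K=\{v\in L^2(0,d):w_v(d)=0\}$. Its positivity expresses the absence of conjugate points. Our main result reads as follows.

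\begin{bigthm}\label{thm:main}
Let $\gamma$ be a regular abnormal curve of corank one which is the only shortest path from $x=\gamma(0)$ to $y=\gamma(d)$. There is a constant $N$ such that the following holds for all sufficiently small $t>0$.
\begin{itemize}
\item[(a)] If $Q$ is positive definite on $\K$, then
$$
t^{N}\exp\bigg({-\frac{d^2}{4t}}-\sqrt{\frac{8d\ell}{3t}}\,\bigg)\le p_t(x,y)\le
t^{-N}\exp\bigg({-\frac{d^2}{4t}}-\sqrt{\frac{8d\ell}{3t}}\,\bigg).
$$
The upper bound is valid without the assumption on the corank.
\item[(b)] If $Q$ takes a negative value on $\K$, then
$$
t^{N}\exp\Big({-\frac{d^2}{4t}}\Big)\le p_t(x,y)\le t^{-N}\exp\Big({-\frac{d^2}{4t}}\Big).
$$
\end{itemize}
\end{bigthm}

Every sufficiently short arc of a regular abnormal curve is the only shortest path between its endpoints \cite{LS}. It also has $Q>0$, because the second term in $Q$ is $O(d)\|v\|_2^2$. Moreover, all nonconstant abnormal curves of a generic distribution have corank one \cite{CJT}. Thus (a) describes the typical local situation, and the non-Gaussian factor cannot be avoided.

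\begin{bigcor}\label{cor:all}
Let $n\ge4$. For every $x$ in a dense open subset of $M$ there are points $y$ arbitrarily close to $x$ such that, with some $c=c(x,y)>0$ and for all small $t$,
$$
p_t(x,y)\le\exp\Big({-\frac{\dist(x,y)^2}{4t}}-\frac{c}{\sqrt t}\Big).
$$
\end{bigcor}

In particular, no inequality $|\nabla\log p_t|^2-\partial_t\log p_t\le C/t$ of Li--Yau type holds on these manifolds, since it would give the lower bound in (b) for all $x,y$. In the basic homogeneous examples the exponent is completely explicit.

\begin{bigcor}\label{cor:ex}
\begin{itemize}
\item[(i)] Every Carnot group of rank two and step at least three has a horizontal unit vector $Y$ for which
$$
p_1(\mathrm{id},\exp rY)\le r^{N}\exp\big({-r^2/4}-\sqrt{8/3}\,r\big)
$$
for large $r$. In the Engel and Cartan groups the reverse inequality holds as well, with $r^{-N}$ in place of $r^N$.
\item[(ii)] Let $M=\R^2\times SO(3)$ be the configuration space of a unit sphere rolling on the plane without slipping or twisting. If $y$ is obtained from $x$ by rolling along a segment of length $d$, then as $t\to0$
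$$
\log p_t(x,y)=-\frac{d^2}{4t}+O\Big(\log\frac1t\Big)-
\begin{cases} d\sqrt{8/(3t)}, & d<2\pi,\\ 0, & d>2\pi.\end{cases}
$$
\end{itemize}
\end{bigcor}

Nowak, Sj\"ogren and Szarek \cite{NSS} proved that the heat kernel of the sphere $S^n$ is comparable, for small $t$, to $t^{-n/2}(t+\pi-d)^{-(n-1)/2}e^{-d^2/4t}$, where $d$ is the distance. They later treated all compact symmetric spaces of rank one \cite{NSS2}. What separates such bounds from the usual Gaussian estimates is that they have the same exponential factor on both sides. This raises the question of what the correct exponential factor is in general.

On a closed Riemannian manifold it is always $e^{-d^2/4t}$. By Molchanov's method \cite{Mol}, the quotient $p_t(x,y)/e^{-d^2/4t}$ lies between constant multiples of $t^{-n/2}$ and $t^{-n+1/2}$ for $x\ne y$, and antipodal points of the sphere give the second extreme. Barilari, Boscain and Neel \cite{BBN}, building on Ben Arous \cite{BA}, proved the same for sub-Laplacians when no shortest path from $x$ to $y$ contains an abnormal arc. Uniform versions are due to Neel and Sacchelli \cite{NeS}. Global bounds with the same Gaussian factor hold on the Heisenberg and H-type groups \cite{Li,El}.

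These works leave out abnormal shortest paths, which are essential in sub-Riemannian geometry, as Montgomery \cite{Mon} discovered. For such paths one has L\'eandre's formula $4t\log p_t(x,y)\to-d^2$ \cite{Le}, the upper bound in (b), and results for some groups of step two, where the corrections are powers of $t$; see e.g.\ \cite{BBN2}. We are not aware of any earlier estimate identifying the exponential behavior along a regular abnormal geodesic. Stretched exponential factors have been found for other reasons: on the diagonal, when there is a drift not tangent to $D$ \cite{BAL}, and with exponent $1/3$ for paths gliding along an obstacle \cite{Hsu}. In Theorem \ref{thm:main} the operator is symmetric and there is no boundary.

We do not find the exact power of $t$, so Theorem \ref{thm:main} is less precise than \cite{NSS} in that respect. We also leave open the case of a degenerate form $Q\ge0$ and the lower bound in higher corank.

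\section{Outline of the proof}\label{sec:out}

Put $\e^2=2t/d$. Let $B_\tau$, $0\le\tau\le d$, be the diffusion generated by $\e^2\Delta/2$, so that $B_d$ has density $p_t$. The exponent in Theorem \ref{thm:main}(a) equals
\begin{equation}\label{defI}
I=\frac d{2\e^2}+\frac4\e\sqrt{\frac\ell3}=\frac d{2\e^2}+\min_{H>0}\Big(\frac{4H}{3\e^2}+\frac\ell H\Big),
\end{equation}
and the minimum is attained at $H=\e\sqrt{3\ell}/2$.

The two terms in the minimum have a simple meaning. Near $\gamma$ one has $dz\approx qu^2\,ds$, so the fluctuations of $u$ push $z$ upwards. To end at $z=0$, the diffusion keeps $u$ unusually small, which accounts for $\ell/H$. It cancels the remaining increase of $z$ by making one loop of height $H$, in which it briefly runs backwards, at a point where $q$ is maximal. This accounts for $4H/(3\e^2)$. The optimal loop is Euler's elastica with one self-intersection; elasticae are familiar as the geodesics of the flat Martinet structure \cite{ABCK}.

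We use three standard facts, see \cite{JS,KS,St}.
\begin{itemize}
\item On compact sets, the scale invariant parabolic Harnack inequality holds for small balls.
\item In local coordinates, $|\xi-\xi'|\lesssim\dist(\xi,\xi')\lesssim|\xi-\xi'|^{1/J}$ for some $J\ge1$.
\item For Borel sets $S,S'$ one has the Davies--Gaffney estimate
\begin{equation}\label{DG}
\|1_Se^{t\Delta}1_{S'}\|_{L^2\to L^2}\le\exp\big({-\dist(S,S')^2/4t}\big).
\end{equation}
\end{itemize}
Let $O_x$ and $O_y$ be the balls of radius $\e^4\simeq t^2$ centered at $x$ and $y$. Their measures are bounded below by a power of $\e$. By Harnack's inequality,
$$
p_{t-t^4}(x,\xi')\lesssim p_t(x,y)\lesssim p_{t+t^4}(\xi,\xi'),\qquad \xi\in O_x,\quad \xi'\in O_y .
$$
Replacing $t$ by $t\pm t^4$ changes the exponents in Theorem \ref{thm:main} by a bounded amount. So \eqref{DG} gives the upper bound in (b), and the rest of Theorem \ref{thm:main} reduces to the following three results. In each of them, $\gamma$ is a regular abnormal curve and the only shortest path from $x$ to $y$.

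\begin{thm}\label{thm:up}
If $Q>0$ on $\K$, then $\int_{O_x}\PP_\xi(B_d\in O_y)\,d\xi\le\e^{-C}e^{-I}$.
\end{thm}

\begin{thm}\label{thm:low}
If $Q>0$ on $\K$ and $\gamma$ has corank one, then $\PP_x(B_d\in O_y)\ge\e^{C}e^{-I}$.
\end{thm}

\begin{thm}\label{thm:conj}
If $Q$ takes a negative value on $\K$ and $\gamma$ has corank one, then $\PP_x(B_d\in O_y)\ge\e^{C}e^{-d/(2\e^2)}$.
\end{thm}

Section \ref{sec:prep} contains the geometric preparation. Theorem \ref{thm:up} is proved in Section \ref{sec:up}, by sorting the paths according to their height and constructing a supersolution for each height. Theorems \ref{thm:low} and \ref{thm:conj} are proved in Sections \ref{sec:low} and \ref{sec:conj}, by a change of measure followed by a finite-dimensional correction of the endpoint. The corollaries are derived in Section \ref{sec:cor}.

\subsection*{Notation}
Throughout, $\e$ is sufficiently small and $L=\log(1/\e)$. We write $A\lesssim A'$ or $A=O(A')$ if $|A|\le CA'$ with $C$ independent of $\e$, and $A\simeq A'$ if this holds in both directions. We put $\sigma=\sqrt q$, $\rho=|u|+|w|+|z|$ and $|\nabla F|^2=(XF)^2+(YF)^2$. Integrals without limits and norms $\|\cdot\|_p$ refer to the interval $(0,d)$. When $n=3$, all terms containing $w$ are absent.

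\section{Technical preparation}\label{sec:prep}

Let $D^2=D+[D,D]$ and $D^3=D^2+[D,D^2]$. The lifts $\lambda$ of regular abnormal curves are the integral curves of a smooth line field on the set of covectors annihilating $D^2$ but not $D^3$ \cite{LS}. So $\gamma$ and $\lambda$ extend slightly beyond the endpoints, and we always use this extension.

To obtain \eqref{adapted}, take a hypersurface $\Sigma\supset\gamma$ transverse to $D$, and choose the frame so that $Y$ is tangent to $\Sigma$. On $\Sigma$, take coordinates $(s,w,z)$ with $Y=\partial_s$. The restriction of $\lambda$ to $T\Sigma$ has constant coefficients, so we may assume that it is $dz$. Finally, let $u$ be the time of the flow of $X$ starting from $\Sigma$. Differentiating $\langle\lambda,X\rangle=0$ along $\gamma$ gives $f=0$ on $\gamma$, and $\partial_uf=q$ there by the definition of $q$. Hence
$$
f=q(s)u+e(s)\cdot w+O(|z|+\rho^2).
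$$
In the same way, the other abnormal lifts are the constant forms $\alpha\cdot dw+\alpha_0\,dz$ with $\alpha\cdot g(s)\equiv0$. Thus $\gamma$ has corank one exactly when the components of $g$ are linearly independent on $[0,d]$.

\begin{lem}\label{lem:nf}
Assume that $Q>0$ on $\K$. There are coordinates $(s,u,w,z)$ near $\gamma$, with $\gamma(s)=(s,0,0,0)$, and an orthonormal frame $X,Y$ such that
\begin{align*}
Xs&=O(\rho), & Ys&=1+a(s)u+O(|w|+\rho^2),\\
Xu&=1+O(\rho^2), & Yu&=0,\\
Xw&=O(\rho^2), & Yw&=g(s)u+O(\rho^2),\\
Xz&=O(\rho^3), & Yz&=q(s)u^2+\Pi_s(w)+O(\rho^3+\rho|z|),
\end{align*}
and $\Delta z=O(\rho^2)$. Here $\Pi_s$ is a positive definite quadratic form, smooth in $s$. In corank one, the components of the new function $g$ are linearly independent on $[0,d]$.
\end{lem}

\begin{proof}
The form $Q$ is a compact perturbation of $\int qv^2$, so it is coercive on $\K$. Hence
$$
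\int\big(qv^2+v\,e\cdot w_v-\delta|w_v|^2\big)\,ds+K|w_v(d)|^2
$$
is coercive on $L^2(0,d)$ if $K$ is large and $\delta>0$ is small. Minimize the same functional over $(s_0,d)$, with $w'=gv$ and a prescribed value $w(s_0)$. By coercivity, the minimum is a quadratic form in $w(s_0)$ whose matrix $S(s_0)$ is bounded uniformly in $s_0$. It satisfies the Riccati equation
$$
S'=q\,jj^{T}+\delta\,\mathrm{Id},\qquad j=\frac{e+2Sg}{2q},\qquad S(d)=K\,\mathrm{Id}.
$$
This equation therefore has a solution in a neighborhood of $[0,d]$, and
$$
qu^2+u\,e\cdot w+w\cdot S'w+2u\,g\cdot Sw=q\,(u+j\cdot w)^2+\delta|w|^2 .
$$

Starting from \eqref{adapted}, take $u+j\cdot w$ and $z+w\cdot Sw$ as the new $u$ and $z$. This gives the formulas for $Ys$ and $Yz$, and $Yw=gu-gj^Tw+O(\rho^2)$. Next replace $w$ by $T(s)w$ and $g$ by $Tg$, where $T'=Tgj^T$ and $T(0)=\mathrm{Id}$. This removes the term $gj^Tw$. Linear independence of the components of $g$ means that the linearized equation for $w$ can reach every value $w(d)$, and these changes preserve that property.

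We still have $X=\partial_u$, so $\Delta z=Y^2z+(\dv Y)Yz$. This is $O(\rho^2)$, because $Yz=O(\rho^2)$ and $Y$ is tangent to $\gamma$. Finally, $\beta=Yu$ is $O(\rho)$, and the frame
$$
(X+\beta Y)/\sqrt{1+\beta^2},\qquad (Y-\beta X)/\sqrt{1+\beta^2}
$$
has all the stated properties.
\end{proof}

These coordinates and this frame are used until the end of Section \ref{sec:low}. The next lemma is a quantitative form of the optimality theorem of Liu and Sussmann \cite{LS}. Let
$$
E(\xi)=\dist(x,\xi)+\dist(\xi,y)-d .
$$

\begin{lem}\label{lem:exc}
Under the assumptions of Theorem \ref{thm:up}, if $E(\xi)$ is small, then the coordinates of $\xi$ satisfy
$$
|u|+|w|^{2/3}+|z|^{1/3}+\dist(s,[0,d])\lesssim E(\xi).
$$
\end{lem}

\begin{proof}
Join $x$ to $\xi$ and $\xi$ to $y$ by shortest paths. The resulting curve has length $d+E(\xi)$ and lies in $\{E\le E(\xi)\}$. These compact sets shrink to $\gamma$ as $E(\xi)\to0$, since $\gamma$ is the only shortest path. So the maximum $H$ of $\max(|u|,|w|^{2/3},|z|^{1/3})$ on the curve is small. The case $H=0$ is trivial. Let $H>0$ be attained at $\xi'$, and put $\mu=\kappa/H^2$,
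$$
\psi_0=s-\mu z,\qquad \psi_1=\psi_0+\iota\big({\pm\mu z}+\mu|w|^2+u^2/H\big).
$$
Here $\kappa,\iota\in(0,1)$ are small constants and the sign is that of $z(\xi')$. Then $\psi_1(\xi')-\psi_0(\xi')\ge\iota\kappa H$.

Let $\psi$ be either function, and $r^2=u^2+|w|^2$. On the curve, $r\lesssim H$ and $\rho\lesssim r+H^3$. Lemma \ref{lem:nf} gives
$$
Y\psi=1-\mu P+O(\rho),\qquad |X\psi|\le2\iota|u|/H+O(\rho),
$$
where $P\simeq r^2$ if $\iota$ is small. Choose $\kappa$ so that $\mu P\le1$, and then $\iota$ with $\iota^2$ much smaller than $\kappa$. We get
$$
|\nabla\psi|^2\le1-c\mu r^2+C(r+H^3)\le1+C'H^2 .
$$
Use $\psi_1$ from $x$ to $\xi'$ and $\psi_0$ from $\xi'$ to $y$. It follows that
$$
d+\iota\kappa H\le(1+C'H^2)\big(d+E(\xi)\big),
$$
so $H\lesssim E(\xi)$. Finally, both $\psi_0(\xi)$ and $d-\psi_0(\xi)$ are at most $(1+C'H^2)(d+E(\xi))$, and $|\psi_0-s|\le H$. This bounds $\dist(s,[0,d])$.
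\end{proof}

\section{Proof of Theorem \ref{thm:up}}\label{sec:up}

Let $E_0=4\sqrt{\ell/3}$. By Lemma \ref{lem:exc}, for a large constant $K$ the set $\{E\le E_0\e\}$ is contained in
$$
\Omega=\big\{|u|\le K\e,\ \ |w|\le K\e^{3/2},\ \ |z|\le K\e^3,\ \ \dist(s,[0,d])\le K\e\big\}.
$$
We take $K$ so large that also $\e/K\le H_0/2$ and $H_0\le K\e$, where $H_0=\ell\e/E_0$.

\subsection{A supersolution}
For $\e/K\le H\le2K\e$ put
$$
\mu=\frac2{H^2},\qquad \eta=\frac{\sigma(s)}H\Big(u-\frac{a(s)}{2\mu q(s)}\Big),\qquad \nu=1-\eta^2 .
$$
With a constant $\beta\ge1$ to be chosen, let $\Omega_H=\Omega\cap\{\nu\ge(\beta\e)^{2/3}\}$. On this set define
$$
\Phi(\eta)=\frac{1-\nu^{3/2}}3+\frac{\beta\e}2\log\nu,\qquad \Psi=\frac{2H}{\e^2\sigma(s)}\,\Phi(\eta),
$$
$$
\vp_\pm=\pm\Big(\frac{s-\mu z}{\e^2}+\frac1H\int_0^s\sigma\Big)-\Psi .
$$

\begin{lem}\label{lem:super}
If $\beta$ is large enough, then uniformly in $H$
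$$
\frac{\e^2}2\big(\Delta\vp_\pm+|\nabla\vp_\pm|^2\big)\le\frac1{2\e^2}+C\qquad\text{in }\Omega_H .
$$
\end{lem}

\begin{proof}
We have $\Phi'=\eta(\sqrt\nu-\beta\e/\nu)$, and $\beta\e\le\nu^{3/2}$ in $\Omega_H$. Therefore $0\le\Phi\le\eta^2$, $|\Phi'|\le|\eta|$, $|\Phi''|\le5\nu^{-1/2}\le5\e^{-1/3}$, and
\begin{equation}\label{Phi}
(\Phi')^2\le\eta^2\nu-\frac{\beta\e\eta^2}{\sqrt\nu},\qquad 1-\Phi''\le\frac{5\eta^2}{\sqrt\nu}+\beta\e .
\end{equation}
The implicit constants below do not depend on $\beta$.

In $\Omega_H$ one has $\rho\lesssim\e|\eta|+\e^{3/2}$. Completing the square gives $au-\mu qu^2=-2\eta^2+O(\e^2)$. So by Lemma \ref{lem:nf}
$$
Y(s-\mu z)=1-2\eta^2-\mu\Pi_s(w)+O(|w|+\e\eta^2+\e^2).
$$
Since $Yu=0$, we have $Y\eta=O(|\eta|+\e)$, and hence $\e^2Y\Psi=O(\e\eta^2+\e^2)$. Thus
$$
\pm\e^2Y\vp_\pm=1-2\eta^2+\frac{\e^2\sigma}H-\mu\Pi_s(w)+O(|w|+\e\eta^2+\e^2).
$$
The third and fourth terms on the right are $O(\e)$. Also $C|w|-2\mu\Pi_s(w)\le C'\e^2$ for any fixed $C$. Squaring, we obtain
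$$
(\e^2Y\vp_\pm)^2\le1-4\eta^2\nu+\frac{2\e^2\sigma}H+C(\e\eta^2+\e^2).
$$
Next, $\e^2X\vp_\pm=-2\Phi'+O(\rho)$ and $|\eta|\e^{3/2}\le\e\eta^2+\e^2$, so
$$
(\e^2X\vp_\pm)^2\le4(\Phi')^2+C(\e\eta^2+\e^2).
$$
Finally, $\mu\Delta z=O(1)$, $|\nabla\eta|^2=\sigma^2/H^2+O(1)$ and $\Delta\eta=O(1/\e)$. These give
$$
\frac{\e^2}2\Delta\vp_\pm=-\frac\sigma H\,\Phi''+O(1).
$$
Adding up, the expression in the lemma is at most
$$
\frac1{2\e^2}+\frac2{\e^2}\big((\Phi')^2-\eta^2\nu\big)+\frac\sigma H(1-\Phi'')+\frac{C\eta^2}\e+C .
$$
By \eqref{Phi}, this does not exceed
$$
\frac1{2\e^2}-(2\beta-C')\frac{\eta^2}{\e\sqrt\nu}+C'(1+\beta),
$$
and we take $\beta\ge C'$.
\end{proof}

\subsection{Decomposition of the paths}
Consider the measure $\int_{O_x}\PP_\xi\,d\xi$ on paths, restricted to those with $B_d\in O_y$. By reversibility, the paths which stay in a set $A$ and lie in a set $S$ at time $\tau$ have measure
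\begin{equation}\label{split}
\int_S\PP_\xi\big(B_\tau\in O_x,\ B_{[0,\tau]}\subset A\big)\,\PP_\xi\big(B_{d-\tau}\in O_y,\ B_{[0,d-\tau]}\subset A\big)\,d\xi .
\end{equation}

Divide $[0,d]$ by a grid of mesh comparable to $\e^{8J+2}$. Apply the exponential martingale inequality in local coordinates. It shows that, outside a set of measure $\exp(-\e^{-3})$, the path moves less than $\e^4$ during each step of the grid which begins within distance $2d$ of $x$. We discard this negligible set.

Suppose first that the path reaches $\{E\ge E_0\e\}$. Then at some grid time $\tau$ it lies in the set $\{E_0\e-2\e^4\le E\le E_0\e\}$. Cut this set into $O(\e^{-4})$ pieces $S$, on each of which $\dist(x,\cdot)$ varies by at most $\e^4$. The distances $d_1,d_2$ from $S$ to $O_x,O_y$ satisfy $d_1+d_2\ge d+E_0\e-5\e^4$. By the Cauchy--Schwarz inequality and \eqref{DG}, the quantity \eqref{split} with $A=M$ is at most
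$$
C\exp\Big({-\frac{d_1^2}{2\e^2\tau}}-\frac{d_2^2}{2\e^2(d-\tau)}\Big)\le C\exp\Big({-\frac{(d_1+d_2)^2}{2\e^2d}}\Big)\lesssim e^{-I}.
$$
There are polynomially many pairs $(\tau,S)$, so these paths are accounted for.

All the other paths stay in $\Omega$. By Lemma \ref{lem:super}, $\exp(\vp_\pm(B_\tau)-\tau/(2\e^2)-C\tau)$ is a supermartingale until $B$ leaves $\Omega_H$. We have $\vp_-\ge-C$ on $O_x\cap\Omega_H$ and $\vp_+\ge d/\e^2+\ell/H-C$ on $O_y\cap\Omega_H$. Use $\vp_-$ for the first factor in \eqref{split} and $\vp_+$ for the second. Since $\vp_++\vp_-=-2\Psi$, we find that for $A=\Omega_H$ and $S\subset\Omega_H$ the quantity \eqref{split} is at most
\begin{equation}\label{splitb}
C\exp\Big({-\frac d{2\e^2}}-\frac\ell H-2\inf_S\Psi\Big).
\end{equation}

Call the maximum of $\sigma(s)|u|$ along a path its height. Observe that $|\eta|=\sigma|u|/H+O(\e)$. Paths of height at most $H_0/2$ stay in $\Omega_{H_0}$. As $\Psi\ge0$ and $\ell/H_0=E_0/\e$, their measure is $O(e^{-I})$ by \eqref{splitb}.

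The remaining heights are covered by $O(\e^{-2/3})$ intervals $[\alpha,\alpha+\e^{5/3}]$ with $H_0/2\le\alpha\le3K\e/2$. For such an interval, take $H=\alpha+K'\e^{5/3}$ with a large constant $K'$. A path whose height is in this interval stays in $\Omega_H$. At some grid time it lies in a set $S=\Omega_H\cap\{\nu\le C\e^{2/3}\}$. On $S$ we have $\Phi\ge1/3-C\e L$ and $\sigma\le1+C\e$, so that
$$
2\Psi\ge\frac{4H}{3\e^2}-CL .
$$
In view of \eqref{defI}, the bound \eqref{splitb} is at most $\e^{-C}e^{-I}$. Summing over the intervals and the grid times proves Theorem \ref{thm:up}. \qed

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

Let $W=(W_1,W_2)$ be a planar Brownian motion. As long as it stays near $\gamma$, the diffusion is the solution of the It\^o equations
\begin{equation}\label{sde}
dF(B)=XF(B)\,dU_1+YF(B)\,dU_2+\frac{\e^2}2\Delta F(B)\,d\tau,\qquad B_0=x,
\end{equation}
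where $F$ runs over the coordinates and $U=\e W$. We extend the coefficients to bounded smooth functions on $\R^n$ with bounded derivatives. The law of $\e W$ is denoted by $\PP$, and we shall replace it by equivalent laws $\QQ_\theta$. The coordinates of $B_\tau$ are written $s,u,w,z$.

We say that an estimate holds \emph{with high probability} if, for each fixed $K$, it holds with probability at least $1-\e^K$, with constants depending on $K$.

\subsection{The change of measure}
Let $H=\e\sqrt{3\ell}/2$ and $\mu=2/H^2$. Choose $\tau_0\in[C_1\e L,d-C_1\e L]$ within distance $C_1\e L$ of a point where $q=1$. The loop is $h=(h_1,h_2)$, where
$$
h_1(\tau)=\frac H{\cosh(2(\tau-\tau_0)/H)},\qquad h_2(\tau)=\tau-\mu\int_0^\tau h_1^2 .
$$
The constant $C_1$ is taken so large that all contributions of the tails of $h_1$ near $0$ and $d$ are $O(\e^{10})$, and we omit such terms. Direct computation gives
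\begin{equation}\label{loop}
|\dot h|=1,\qquad \ddot h_1=2\mu h_1\dot h_2,\qquad h_2(d)=d-2H,\qquad \int h_1^2\dot h_2=-\frac{H^3}3 .
\end{equation}

The confinement is provided by the Ornstein--Uhlenbeck process
$$
dV=-\omega V\,d\tau+\e\,dW_1,\qquad V(0)=0,\qquad \omega(\tau)=2\sigma(\tau)/H .
$$
It is the image of white noise under a kernel bounded by $\e e^{-c|\tau-\tau'|/\e}$. So its covariance operator has norm $O(\e^4)$ and Hilbert--Schmidt norm $O(\e^{7/2})$. Its variance at time $\tau$ is $\e^2/(2\omega)+O(\e^4+\e^3e^{-c\tau/\e})$. Hence the mean of $\int qV^2$ is
$$
\e^2H\ell/4+O(\e^4)=H^3/3+O(\e^4).
$$
The usual tail bounds for linear and quadratic Gaussian functionals show that, with high probability,
\begin{equation}\label{gauss}
\begin{gathered}
\|W_2\|_\infty\lesssim\sqrt L,\qquad \|V\|_\infty\lesssim\e^{3/2}\sqrt L,\qquad
\int qV^2-\frac{H^3}3=O(\e^{7/2}\sqrt L),\\
\sup_\tau\Big|\int_0^\tau FV\Big|\lesssim\e^2\sqrt L\,\|F\|_2
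\end{gathered}
\end{equation}
for any given deterministic $F$. For the supremum, use a grid cutting $\int F^2$ into about $1/\e$ equal parts, together with the bound $\|V\|_2\lesssim\e^{3/2}$ which follows from the first line.

Since $\gamma$ has corank one, there is $\chi\in C_c^\infty((0,d);\R^{n-3})$ with $\int g\chi^T=\mathrm{Id}$. Let $R=R_0\sqrt L$, with a constant $R_0\ge1$ to be chosen. For $\theta=(\theta_0,\theta_1,\theta_2,\theta')\in[-R,R]^n$ define $k=(k_1,k_2)$ by
\begin{align*}
k_1&=-h_1(0)+\e^{1/2}\theta_1\big(h_1-h_1(0)\big)+\e^{3/2}\theta_2\,\frac\tau d\,e^{(\tau-d)/\e}+\e^2\theta'\cdot\chi,\\
k_2&=\e\theta_0\tau .
\end{align*}
Then
\begin{equation}\label{kb}
\begin{gathered}
\|k_1\|_\infty\lesssim\e^{3/2}R,\qquad \|k_1\|_1+\|k_1\|_2\lesssim\e^2R,\\
\|\dot k\|_2\lesssim\e R,\qquad \|\dot k\|_\infty\lesssim\e^{1/2}R .
\end{gathered}
\end{equation}
All implicit constants in this section are independent of $R_0$, provided that $\e$ is small in terms of $R_0$.

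Let $\QQ_\theta$ be the law of
$$
U=h+\zeta,\qquad \zeta=(V,\e W_2)+k,
$$
and put
$$
\Lambda=2\int h_1\dot h_2\,\zeta_1\,d\tau+\int h_1^2\,d\zeta_2 .
$$

\begin{lem}\label{lem:dens}
For each $\theta$, with high probability
$$
\log\frac{d\QQ_\theta}{d\PP}(U)=\frac\ell H+\frac1{\e^2}\Big(\frac d2+\zeta_2(d)-\mu\Lambda-\mu\int qV^2\Big)+O(R^2).
$$
\end{lem}

\begin{proof}
By the Girsanov and Cameron--Martin formulas, the left-hand side multiplied by $\e^2$ equals
$$
\Big[{-\int\omega V\,dV}-\frac12\int\omega^2V^2\Big]
+\Big[\frac12\int|\dot h|^2+\int\dot h\cdot d\zeta\Big]
+\Big[\int\dot k\cdot d(V,\e W_2)+\frac12\int|\dot k|^2\Big].
$$
It\^o's formula gives
$$
-2\int\omega V\,dV=\e^2\int\omega+\int\dot\omega V^2-\omega(d)V(d)^2 .
$$
Since $\int\omega=2\ell/H$ and $\omega^2=2\mu q$, the first bracket is $\e^2\ell/H-\mu\int qV^2+O(\e^2L)$. By \eqref{loop} and an integration by parts, the second bracket is $d/2+\zeta_2(d)-\mu\Lambda$. The third is $O(\e^2R^2)$, by \eqref{gauss}, \eqref{kb} and the equation for $V$.
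\end{proof}

\subsection{The endpoint}
Let $B^\theta$ be the solution of \eqref{sde} driven by $U=h+\zeta$. In terms of the coordinates of $B^\theta_d$, define
$$
\F(\theta)=\Big(\frac{s-d}{\e d},\ -\frac{3z}{2H^3\e^{1/2}},\ \frac u{\e^{3/2}},\ \frac w{\e^2}\Big).
$$

\begin{lem}\label{lem:end}
For each $\theta$, with high probability the path $B^\theta$ stays near $\gamma$, one has $|\F(\theta)-\theta|\le C_0\sqrt L$, and
\begin{align}
s(d)&=d-2H+\zeta_2(d)+O(\e^2R),\label{send}\\
z(d)&=\Lambda+\int qV^2-\frac{H^3}3+O(\e^4R^2).\label{zend}
\end{align}
\end{lem}

\begin{proof}
All estimates below hold with high probability. The drift of $U_1$ is $\dot h_1+\dot k_1-\omega V$, whose $L^2$ norm is $O(\e^{1/2})$. The drift of $U_2$ is $1-\mu h_1^2+\e\theta_0$, which is bounded. Let $F$ be an adapted process. On the event where $\|F\|_1\le m_1$ and $\|F\|_2\le m_2$, for given numbers $m_1,m_2$, the exponential martingale inequality yields
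\begin{equation}\label{ib}
\sup_\tau\Big|\int_0^\tau F\,dU_1\Big|\lesssim\e^{1/2}m_2,\qquad
\sup_\tau\Big|\int_0^\tau F\,dU_2\Big|\lesssim m_1+\e\sqrt L\,m_2 .
\end{equation}

Stop the process when $|u-U_1|+|w|+|z|$ reaches $\e^{7/4}$ or $|s-\tau|$ reaches $\e^{1/2}$. Up to this time $\rho\lesssim h_1+|V|+|k_1|+\e^{7/4}$, and so
$$
\|\rho\|_\infty\lesssim\e,\qquad \|\rho\|_1\lesssim\|\rho\|_2\lesssim\e^{3/2},\qquad \int\rho^j\lesssim\e^{j+1}\quad(j\ge2).
$$
From Lemma \ref{lem:nf} and \eqref{ib} we get $|z|\lesssim\e^3$ and $|s-U_2|\lesssim\e^{3/2}$. The second bound implies $|s-\tau|\lesssim\e R$. Using this in the equation for $u$, we obtain
\begin{equation}\label{ueq}
u=h_1+v+O(\e^3R),\qquad v=V+\tilde k,\qquad \tilde k=k_1+\frac{\e^2}2\int_0^\tau\Delta u(\gamma(\tau'))\,d\tau' .
\end{equation}
The function $\tilde k$ is deterministic and satisfies the bounds for $k_1$ in \eqref{kb}.

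Let $G$ be $a$ or $g$. In $\int_0^\tau G(s)u\,dU_2$, replacing $G(s)$ by $G(\tau')$ and $dU_2$ by $d\tau'$ causes an error $O(\e^2+\e^{5/2}R)$. Since $\|h_1\|_1\lesssim\e^2$, it follows from \eqref{gauss} and \eqref{ueq} that
$$
\int_0^\tau G(s)u\,dU_2=\int_0^\tau Gk_1\,d\tau'+O(\e^2\sqrt L).
$$
The other terms in the equation for $w$ contribute $O(\e^2)$. Hence $|w|\lesssim\e^2R$, and then $|s-U_2|\lesssim\e^2R$. These bounds are smaller than the thresholds, so the process is not stopped before time $d$. We have proved \eqref{send}, and also
$$
s(d)-d=\e\theta_0d+O(\e\sqrt L),\quad u(d)=\e^{3/2}\theta_2+O(\e^{3/2}\sqrt L),\quad w(d)=\e^2\theta'+O(\e^2\sqrt L).
$$

It remains to consider $z$. By Lemma \ref{lem:nf}, \eqref{ib} and the bounds just obtained,
$$
z(d)=\int q(s)(h_1+v)^2\,dU_2+O(\e^4R^2).
$$
We expand the square and use
\begin{gather*}
|q(s)-1|\lesssim\e R^2+|\tau-\tau_0|,\qquad |q(s)-q(\tau)|\lesssim\e R,\\
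\|v\|_\infty\lesssim\e^{3/2}R,\qquad \|v\|_2\lesssim\e^{3/2},\qquad |v-\zeta_1|\lesssim\e^2 .
\end{gather*}
Together with $\|h_1\|_1\lesssim\e^2$, $\|h_1\|_2\lesssim\e^{3/2}$ and \eqref{loop}, these give
\begin{align*}
\int q(s)h_1^2\,dU_2&=-\frac{H^3}3+\int h_1^2\,d\zeta_2+O(\e^4R^2),\\
\int q(s)h_1v\,dU_2&=\int h_1\dot h_2\,\zeta_1\,d\tau+O(\e^4R^2),\\
\int q(s)v^2\,dU_2&=\int qv^2\,d\tau+O(\e^4R^2)=\int qV^2\,d\tau+O(\e^4R^2).
\end{align*}
In the last step we applied \eqref{gauss} with $F=q\tilde k$. This proves \eqref{zend}.

The part of $\Lambda$ coming from $(V,\e W_2)$ is a centered Gaussian variable of variance $O(\e^7)$. By \eqref{loop}, the part coming from $k$ is $-\frac23H^3\e^{1/2}\theta_1+O(\e^4R)$. So \eqref{gauss} and \eqref{zend} imply
$$
z(d)=-\tfrac23H^3\e^{1/2}\theta_1+O(\e^{7/2}\sqrt L).
$$
This completes the estimate of $\F(\theta)-\theta$.
\end{proof}

\subsection{Reaching $O_y$}\label{ssec:land}
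In the drift of $U_1$, truncate $V$ at the level $\e$. With high probability this changes nothing. The drifts in \eqref{sde} are then uniformly bounded, and uniformly Lipschitz in the position and in $\theta$. Consequently $\mathbb E|B^\theta_d-B^{\tilde\theta}_d|^p\lesssim|\theta-\tilde\theta|^p$ for every $p\ge2$. By Kolmogorov's criterion, there is a version of $\theta\mapsto B^\theta_d$ which, with probability at least $3/4$, satisfies
\begin{equation}\label{hold}
|B^\theta_d-B^{\tilde\theta}_d|\le\e^{-1}|\theta-\tilde\theta|^{1/2}\qquad\text{on }[-R,R]^n .
\end{equation}

Let $m=8J+20$, and take an $\e^m$-net in $[-R,R]^n$ with at most $\e^{-n(m+1)}$ points. Apply Lemmas \ref{lem:dens} and \ref{lem:end} with $K=n(m+1)+1$. This fixes $C_0$, and we set $R_0=2C_0+1$. With probability at least $1/2$, the estimate \eqref{hold} holds and the conclusions of both lemmas hold at all points of the net.

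On this event, $|\F(\theta)-\theta|\le C_0\sqrt L+1\le R$ in the whole cube. So $\theta\mapsto\theta-\F(\theta)$ maps the cube into itself. By Brouwer's theorem $\F$ has a zero, and there $B^\theta_d=y$. At the nearest point of the net, $|B^\theta_d-y|\le\e^{4J+9}$, and thus $B^\theta_d\in O_y$. At this point \eqref{send} and \eqref{zend} become
$$
\zeta_2(d)=2H+O(\e^2R),\qquad \mu\Big(\Lambda+\int qV^2\Big)=\frac{2H}3+O(\e^2R^2).
$$
Lemma \ref{lem:dens} now gives
\begin{equation}\label{cost}
\log\frac{d\QQ_\theta}{d\PP}\le\frac d{2\e^2}+\frac{4H}{3\e^2}+\frac\ell H+CL=I+CL .
\end{equation}

By the pigeonhole principle, there is a fixed point $\theta$ of the net such that, with $\QQ_\theta$-probability at least $\e^{n(m+1)}/2$, the path stays near $\gamma$, ends in $O_y$ and satisfies \eqref{cost}. The $\PP$-probability of this event is at least $\e^{C}e^{-I}$. Theorem \ref{thm:low} is proved. \qed

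\section{Proof of Theorem \ref{thm:conj}}\label{sec:conj}

We return to the coordinates \eqref{adapted}, and let $\chi$ be as in Section \ref{sec:low}. Test functions are dense in $\K$, and $Q$ is a compact perturbation of a positive form. So there are $\chi_\pm\in\K\cap C_c^\infty(0,d)$ with $Q(\chi_\pm)=\pm1$ and $Q(\chi_+,\chi_-)=0$.

We first show that $\int av=0$ for all $v\in\K$. Suppose that this fails for a test function $v_*\in\K$. For large $T$, the equation $Q(v_*+T\chi_++T'\chi_-)=0$ has two simple roots $T'$. The integral of $a(v_*+T\chi_++T'\chi_-)$ cannot vanish for both roots and all large $T$. Changing the sign if necessary, we find a test function $v\in\K$ with
$$
Q(v)=0,\qquad Q(v,\chi_-)\ne0,\qquad \int av>0 .
$$
Consider the horizontal curves from $x$ given by $u=\kappa(v+\theta_1\chi_-+\theta'\cdot\chi)(s)$, $0\le s\le d$. The pair $(w(d)/\kappa,\,z(d)/\kappa^2)$ is smooth in $(\kappa,\theta_1,\theta')$. At $\kappa=0$ it equals $(\theta',Q(v+\theta_1\chi_-+\theta'\cdot\chi))$. By the implicit function theorem, the curve ends at $y$ for suitable $\theta_1,\theta'=O(\kappa)$. Its length is $d-\kappa\int av+O(\kappa^2)$, which is less than $d$ for small $\kappa>0$. This is a contradiction. Hence there is a vector $\alpha$ such that
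\begin{equation}\label{normal}
\int av=\alpha\cdot w_v(d),\qquad v\in L^2(0,d).
\end{equation}

Choose a smooth $\chi_0\in\K$ with $\chi_0(0)=0$ and $\chi_0(d)=1$. Let $R=R_0\sqrt L$, with constants $R_0\ge R_1\ge1$. Let $\theta$ run over the box where $|\theta_1|\le R/2$ and all the other coordinates are at most $R_1\sqrt L$ in absolute value. Put
$$
\tilde v=R\chi_++(R+\theta_1)\chi_-+\theta_2\chi_0+\theta'\cdot\chi,\qquad v=v_0+\tilde v,
$$
where $dv_0=bv_0\,d\tau+dW_1$ and $v_0(0)=0$. We drive \eqref{sde} by
$$
U_1=\e\Big(W_1+\tilde v-\int_0^\tau b\tilde v\Big),\qquad U_2=\tau+\e(W_2+\theta_0\tau),
$$
and denote the law of $U$ by $\QQ_\theta$.

With high probability, $W$ and $v_0$ are $O(\sqrt L)$. Stop the process when $\rho+|s-\tau|$ reaches $\e^{3/4}$. The exponential martingale inequality and Gronwall's lemma give $\rho+|s-\tau|\lesssim\e R$, so the process is not stopped. Insert this bound in \eqref{sde}, and recall that $Xz=0$ while $Yz$ and $\Delta z$ are $O(\rho^2)$. We obtain
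\begin{gather*}
u=\e v+O(\e^2R^2),\qquad w=\e w_v+O(\e^2R^2),\qquad z=O(\e^2R^2),\\
s(d)=U_2(d)+\e\int av+O(\e^2R^2),\qquad z(d)=\e^2Q(v)+O(\e^3R^3).
\end{gather*}
By \eqref{normal}, $s(d)-\alpha\cdot w(d)=U_2(d)+O(\e^2R^2)$. Also $Q(v)=-2R\theta_1-\theta_1^2+O(RR_1\sqrt L)$. In terms of the coordinates of the endpoint, define
$$
\F(\theta)=\Big(\frac{s-\alpha\cdot w-d}{\e d},\ -\frac z{2R\e^2},\ \frac u\e,\ \frac w\e\Big).
$$
The component of $\F(\theta)-\theta$ corresponding to $\theta_1$ is at most $R/8+CR_1\sqrt L$ in absolute value. The others are at most $C\sqrt L$. Here $C$ does not depend on $R_0$ or $R_1$.

Choose first $R_1$ and then $R_0$ large. The argument of Section \ref{ssec:land} then applies to our box. It gives a fixed $\theta$ such that, with probability at least $\e^C$, the above estimates hold and $|B^\theta_d-y|\le\e^{4J+9}$. On this event $U_2(d)=d+O(\e^2L)$. By the Cameron--Martin formula,
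$$
\log\frac{d\QQ_\theta}{d\PP}=\frac{U_2(d)-d/2}{\e^2}+O(L)=\frac d{2\e^2}+O(L).
$$
The first equality here holds with high probability, and is included among the estimates imposed at the points of the net. Theorem \ref{thm:conj} follows. \qed

\section{Proofs of Corollaries \ref{cor:all} and \ref{cor:ex}}\label{sec:cor}

Consider the dense open set where $D^2$ and $D^3$ have locally constant rank. There $D^2$ has rank three and $D^3\ne D^2$, since $D$ is bracket generating and $n\ge4$. A covector at $x$ which annihilates $D^2$ but not $D^3$ determines a regular abnormal curve starting at $x$. The upper bound in Theorem \ref{thm:main}(a), applied to its short arcs, proves Corollary \ref{cor:all}.

In a Carnot group as in Corollary \ref{cor:ex}(i), take a nonzero functional $\lambda_0$ on the third layer and extend it by zero to the other layers. Choose a left-invariant orthonormal frame with $\lambda_0([Y,[X,Y]])=0$. Then $\lambda_0([X,[X,Y]])\ne0$. The covector transported along $\exp(sY)$ takes the value $\lambda_0(e^{s\,\mathrm{ad}Y}Z)$ on a left-invariant field $Z$. So this line is regular abnormal with constant $q$, and $\ell=d$. In step three, that is, in the Engel and Cartan groups, $Y$ and the vectors $e^{s\,\mathrm{ad}Y}X$ span $\ker\lambda_0$. Hence the corank is one. It remains to apply Theorem \ref{thm:main}(a) to a short segment and to dilate, with $r=d/\sqrt t$.

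For the rolling sphere, let $A_1,A_2,A_3$ be a basis of $\mathfrak{so}(3)$ with $[A_1,A_2]=A_3$ and cyclically. The frame consists of the left-invariant fields $X=\partial_u+A_1$ and $Y=\partial_s+A_2$, where $(u,s)$ are the planar coordinates. By symmetry, we may take $\gamma(s)=\exp(sY)$. It is the only shortest path, because its projection to the plane is a segment. Write the orientation of the sphere as
$$
\exp\big(w_1A_1+w_2A_3-\tfrac12zA_2\big)\,e^{sA_2}\,e^{uA_1}.
$$
These coordinates satisfy \eqref{adapted}, with
$$
g=(\sin s,\cos s),\qquad q=1,\qquad e\cdot w=w_1\cos s-w_2\sin s .
$$
So the corank is one and $\ell=d$. Put $F=-e\cdot w_v$. Then $F''+F=v$, and $v\in\K$ means that $F$ and $F'$ vanish at $0$ and $d$. Therefore
$$
Q(v)=\int(F''+F)F''=\int\big((F'')^2-(F')^2\big).
$$
The function $F'$ has mean zero and vanishes at both ends. By Wirtinger's inequality, $Q>0$ for $d<2\pi$. For $d>2\pi$, the choice $F'=\sin(2\pi s/d)$ gives a negative value. Now (ii) follows from Theorem \ref{thm:main}. \qed

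\end{document}
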